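\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\ve}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\M}{\mathbf M}
\newcommand{\F}{\mathcal F}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\Hs}{\mathcal H}
\newcommand{\U}{\mathfrak U}
\newcommand{\nn}{\mathfrak n}
\newcommand{\CC}{\mathscr C}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\dist}{\operatorname{dist}}

\title[Ginzburg--Landau min-max energies and widths]{Convergence of Ginzburg--Landau min-max energies to the Almgren--Pitts widths in codimension two}
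\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a closed oriented Riemannian manifold of dimension at least three, we prove that the min-max values of the Ginzburg--Landau functional, divided by $\pi|\log\ve|$, converge to the Almgren--Pitts widths for integral cycles of codimension two. The result covers the two-parameter min-max value, the energy barrier between homotopy classes and, when the first Betti number vanishes, the whole equivariant spectrum. The main tool is a cube-by-cube vortex construction with parameters. It turns a sweepout into one that has multiplicity one up to a uniformly small error.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem and an overview of earlier work}
This paper concerns the min-max values of the Ginzburg--Landau functional
$$
E_\ve(u)=\int_M e_\ve(u),\qquad e_\ve(u)=\frac12|\nabla u|^2+\frac1{4\ve^2}(1-|u|^2)^2 .
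$$
Here
\begin{itemize}
\item $M$ is a closed, connected, oriented Riemannian manifold of dimension $n\geq3$.
\item $u$ belongs to the energy space $H=H^1(M,\C)\cap L^4(M,\C)$.
\item $\ve>0$ is a small parameter, the thickness of a vortex.
\end{itemize}
A map with energy of order $|\log\ve|$ has modulus close to one away from its \emph{vortices}. These form an oriented set of codimension two, which costs at least $\pi|\log\ve|$ per unit area.

\medskip
After the planar theory of Bethuel, Brezis, and H\'elein \cite{BBH}, minimizers in higher dimension were related to area-minimizing currents by Rivi\`ere \cite{Riv}, Lin and Rivi\`ere \cite{LR}, and Sandier \cite{San}; see \cite{CFW} for recent work. Jerrard and Soner \cite{JS} and Alberti, Baldo, and Orlandi \cite{ABO} proved that $E_\ve/(\pi|\log\ve|)$ $\Gamma$-converges to the mass of integral cycles. In three dimensions, Rom\'an \cite{Rom} obtained the lower bound at fixed $\ve$. He places a grid by averaging and replaces the vorticity, cube by cube, with minimal connections between its traces on the faces.

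$\Gamma$-convergence does not determine the energy of saddle points. Such critical points can be found near a given nondegenerate minimal submanifold \cite{JSt,DP}. On an arbitrary manifold, Stern \cite{Ste} and Cheng \cite{Che} obtained them from the two-parameter min-max value
\begin{equation}\label{ceps}
c_\ve=\inf\Big\{\max_{\overline{\mathbb D}}E_\ve\circ F\ \Big|\ F\in C(\overline{\mathbb D},H),\ F(y)\equiv y\text{ for }y\in\partial\mathbb D\Big\},
\end{equation}
where $\mathbb D\subset\C$ is the unit disc. This number lies between two positive multiples of $|\log\ve|$. It is natural to ask whether $c_\ve/(\pi|\log\ve|)$ converges to its geometric counterpart, the width of Almgren and Pitts \cite{Alm,Pit}.

In codimension one, the corresponding question for the Allen--Cahn functional is settled. Guaraco and Gaspar \cite{Gua,GG} bounded the min-max values from below by the widths, and Dey \cite{Dey} proved equality. In codimension two, lower bounds by widths were proved by Stern \cite{Ste2} for paths and the $p$-energy, and by Parise, Pigati, and Stern \cite{PPS} for the self-dual Yang--Mills--Higgs energy. To the best of our knowledge, no matching upper bound was known on a general manifold, nor was it known that $c_\ve/|\log\ve|$ has a limit.

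The upper bound requires recovery sequences that depend continuously on a parameter. A cycle of codimension two has no signed distance function from which to build them. Moreover, the natural map with a vortex of multiplicity $d$ pays $d^2$ instead of $|d|$. Sheets must therefore be separated, continuously and uniformly along the family.

\subsection{Convergence of the min-max energies}
Let $\ZZ$ be the space of boundaries of integral $(n-1)$-currents in $M$, with the flat distance given by $\F(T)=\min\{\M(S)\ |\ \partial S=T\}$. As in \cite{MN}, a \emph{sweepout} is a continuous map $\Phi$ from a finite simplicial complex $X$ to $\ZZ$ with no concentration of mass:
$$
\lim_{r\to0}\ \sup_{x\in X,\,y\in M}|\Phi(x)|(B_r(y))=0 .
$$
Almgren \cite{Alm} identified $\pi_k(\ZZ,0)$ with $H_{n-2+k}(M,\Z)$. For $k=1,2$ and a class $\alpha$ in this group, the \emph{width} $W(\alpha)$ is the infimum of $\sup_x\M(\Phi(x))$ over the sweepouts $\Phi:([0,1]^k,\partial[0,1]^k)\to(\ZZ,0)$ that represent $\alpha$.

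\begin{theorem}\label{T1}
The min-max values \eqref{ceps} satisfy
$$
\lim_{\ve\to0}\frac{c_\ve}{\pi|\log\ve|}=W([M]).
$$
\end{theorem}

Every homotopy class of maps $M\to S^1$ contains a harmonic map. Our second result computes the energy needed to pass from one class to another.

\begin{theorem}\label{T2}
Let $\gamma_0,\gamma_1:M\to S^1$ be harmonic, and let $\alpha\in H_{n-1}(M,\Z)$ be Poincar\'e dual to $[\gamma_1]-[\gamma_0]\in H^1(M,\Z)$. Let $b_\ve$ be the infimum of $\max E_\ve$ over the continuous paths in $H$ from $\gamma_0$ to $\gamma_1$. Then
$$
\lim_{\ve\to0}\frac{b_\ve}{\pi|\log\ve|}=W(\alpha).
$$
\end{theorem}

\begin{remark}
When $b_1(M)=0$, the energy of the solutions at level $c_\ve$ concentrates on a stationary rectifiable varifold \cite{Ste}. By Theorem \ref{T1}, its mass is exactly $W([M])$. We do not address its integrality, which can fail for general solutions \cite{PS}.
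\end{remark}

\subsection{Application to the equivariant spectrum}
The energy is invariant under multiplication by $S^1$. For $p\geq1$, let $c_{\ve,p}$ be the infimum of $\max_PE_\ve\circ F$ over all continuous equivariant maps $F:P\to H$. Here $P$ ranges over the principal circle bundles over finite complexes whose Euler class satisfies $e(P)^p\neq0$.

If $b_1(M)=0$, a sweepout $\Phi$ determines a circle bundle over $X$, formed by the canonical maps of Section \ref{S3}. On a based $2$-sphere, its Euler class $\lambda(\Phi)$ is, up to sign, Almgren's class of $\Phi$. Let $\omega_p$ be the infimum of $\sup_x\M(\Phi(x))$ over the sweepouts with $\lambda(\Phi)^p\neq0$. This is the analog, with integer coefficients, of the volume spectrum of Gromov and Guth \cite{Gut}.

\begin{theorem}\label{T3}
If $b_1(M)=0$ then, for every $p\geq1$,
$$
\lim_{\ve\to0}\frac{c_{\ve,p}}{\pi|\log\ve|}=\omega_p .
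$$
\end{theorem}

\subsection{About the proofs}
Our construction shares a feature with that of \cite{Rom}: on a grid placed by averaging, a configuration can be replaced cube by cube, provided that the traces on the faces are connected at small cost. We work with two cycles that are close in the flat norm. Their traces on a good grid are joined by a small connection, so one can pass from one cycle to the other one cube at a time. With several parameters, each simplex of the parameter space receives its own grid.

Interpolation by cutting and contracting goes back to Almgren \cite{Alm} and Pitts \cite{Pit}, and was developed in \cite{MN,GL}. Those constructions control the mass. The Ginzburg--Landau energy instead sees the integral of the \emph{square} of the multiplicity, and this is what our construction controls. We list the cubes so that the mass stays below a convex combination of the given masses. We then separate the sheets of all the intermediate cycles by a single local rule. For one cycle, such a separation is used in \cite{ABO}. Locality allows us to join the separated cycles by contractions in small balls.

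The recovery family is obtained by applying the heat semigroup to the canonical $S^1$-valued maps of the resulting cycles. For the opposite inequality we use the same interpolation. Concentration of energy is first removed by the gradient flow, an idea taken from \cite{PPS}.

\subsection*{Outline of the paper}
Section \ref{S2} contains notation and the choice of grid. Section \ref{S3} introduces canonical maps and a min-max problem that includes the three above. Section \ref{S4} contains the construction with parameters. The upper and lower bounds are proved in Sections \ref{S5} and \ref{S6}, and the main results in Section \ref{S7}.

\section{Preliminaries}\label{S2}
We write $\M(T)$ for the mass of a current and $|T|$ for its mass measure. By the compactness theorem and the isoperimetric inequality \cite{Fed}, the set $\ZZ_\Lambda=\{T\in\ZZ\ |\ \M(T)\leq\Lambda\}$ is compact, and its topology is that of weak convergence. We denote by $T^\flat$ the form with measure coefficients that represents $T$, with signs such that $(\partial T)^\flat=dT^\flat$. Unless otherwise stated, $C$ depends only on $M$.

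Let $\Delta=dd^*+d^*d$, let $\Delta^{-1}$ be its Green operator, and let $p_t$ be the scalar heat kernel. We use the Gaussian bounds and short-time asymptotics of $p_t$, and the following standard estimates, for $0<t\leq1$, forms $\xi$, and functions $f$:
\begin{equation}\label{heat}
\begin{gathered}
|e^{-t\Delta}\xi|\leq e^{Ct}e^{-t\Delta}|\xi|,\qquad
\|d^*e^{-t\Delta}\xi\|_{L^1}\leq Ct^{-1/2}\|\xi\|_{L^1},\\
\|de^{-t\Delta}f\|_{L^\infty}\leq Ct^{-1/2}\|f\|_{L^\infty}.
\end{gathered}
\end{equation}

For an integer rectifiable $(n-2)$-current $Z$ with multiplicity $\theta$, set
$$
\M_2(Z)=\int\theta^2\,d\Hs^{n-2},\qquad N_t(Z)=\sqrt{8\pi t}\,\big\|e^{-t\Delta}|Z|\big\|_{L^2}.
$$
Both $\M_2^{1/2}$ and $N_t$ are subadditive, and $\M\leq\M_2$. We say that $Z$ has \emph{growth} $K$ if $|Z|(B_r(y))\leq Kr^{n-2}$ for all balls.

\begin{lemma}\label{LN}
Assume that $Z$ has growth $K$.
\begin{enumerate}
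\item $N_t(Z)^2\to\M_2(Z)$ as $t\to0$.
\item Fix $L\geq1$. Consider the smooth maps $f$ with values in $M$ that are defined near $\operatorname{supp}Z$ and, for some $s\in(0,1]$, satisfy
$$
L^{-1}s\,d(y,y')\leq d(f(y),f(y'))\leq Ls\,d(y,y')\quad\text{on }\operatorname{supp}Z.
$$
Then $f_\#Z$ has growth $C_LK$, and $\limsup_{t\to0}\sup_fN_t(f_\#Z)^2\leq C_L\M_2(Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $N_t(Z)^2=8\pi t\iint p_{2t}\,d|Z|\,d|Z|$. The function $8\pi t\int p_{2t}(y,\cdot)\,d|Z|$ is bounded by $CK$. It tends to $\theta(y)$ wherever $|Z|$ has an approximate tangent plane. This gives (1).

In (2), we have $|f_\#Z|\leq(Ls)^{n-2}f_\#|Z|$, which gives the growth. The Gaussian upper bound yields, with $c>0$ depending on $L$ and $M$,
$$
N_t(f_\#Z)^2\leq C_Ls^{n-2}G(\sqrt t/s),\qquad G(r)=r^{2-n}\iint e^{-c\,d(y,y')^2/r^2}\,d|Z|\,d|Z|.
$$
As in (1), $G$ is bounded and $\limsup_{r\to0}G(r)\leq C_L\M_2(Z)$. We use the second fact for $s\geq s_0$ and the first for $s<s_0$. Since $n\geq3$, letting $t\to0$ and then $s_0\to0$ proves the claim.
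\end{proof}

By Nash's theorem, we may regard $M$ as a smooth semialgebraic submanifold of some $\R^\ell$. We keep the given metric on $M$, which is equivalent to the induced one. The nearest point retraction $\Pi$ from a tubular neighborhood onto $M$ is smooth and semialgebraic.

A \emph{chain} is an integral current in $M$ that is a finite integer combination of oriented semialgebraic submanifolds. Chains are stable under sums, boundaries, and restriction to semialgebraic sets. If $V$ is polyhedral then $\Pi_\#V$ is a chain. Finitely many semialgebraic sets admit a common stratification into smooth cells \cite{BCR}. A semialgebraic set of dimension at most $k$ has $\Hs^k$-measure at most $Kr^k$ in any ball of radius $r$, and $K$ is uniform in semialgebraic families \cite{YC}.

\subsection{Choice of grid}
A grid of side $\rho$ is a translate of the standard tiling of $\R^\ell$ by closed cubes of side $\rho$. If $B$ is a chain and $R$ is a union of cubes, we write
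$$
\langle B,R\rangle=\partial(B\res R)-(\partial B)\res R .
$$

\begin{lemma}[Choice of grid]\label{Lgrid}
For each $\rho\in(0,1)$ there is $C_\rho$ with the following property. Consider a finite list of chains. Let $B_1,\dots,B_d$ be $(n-1)$-chains of the list, and let $\lambda_1,\dots,\lambda_d$ be mass measures of chains of the list. Then there are a grid of side $\rho$ and an ordering $\CC_1,\dots,\CC_N$ of the cubes that meet $M$, with $N\leq C_\rho$, such that the sets $R_a=\CC_1\cup\dots\cup\CC_a$, $0\leq a\leq N$, satisfy the following.
\begin{enumerate}
\item The chains of the list and their boundaries give no mass to the faces.
\item $\sum_l\M(\langle B_l,R_a\rangle)\leq C_\rho\sum_l\M(B_l)$.
\item $\M(\langle U,R_a\rangle)\leq C_\rho(\M(U)+\M(\partial U))$ for every $n$-chain $U$ of the list.
\item $|\lambda_l(R_a)-\frac aN\lambda_l(M)|\leq d\max_{l',i}\lambda_{l'}(\CC_i)$ for every $l$.
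\end{enumerate}
\end{lemma}

\begin{proof}
For almost every translation, all faces are transverse to $M$ and to the strata of the chains and of their boundaries. Then (1) holds, and $\M(\langle B,R_a\rangle)$ is at most the total mass of the slices of $B$ by the hyperplanes of the grid. By the co-area formula, the mean of this total mass over translations is at most $C\rho^{-1}\M(B)$. So we can choose a translation for which (2) holds.

Let $\Gamma$ be the intersection of $M$ with these hyperplanes. Then $\Hs^{n-1}(\Gamma\cap B_r(y))\leq C_\rho r^{n-1}$ for all balls. For measures with this growth, the trace inequality of Meyers and Ziemer \cite{MZ} gives $\int_\Gamma|U|\,d\Hs^{n-1}\leq C_\rho\|U\|_{BV}$. This is (3), since an $n$-chain is an integer-valued $BV$ function.

Finally, Steinitz's lemma \cite{GS} states that vectors of norm at most $\beta$ in a $d$-dimensional normed space, with sum zero, can be ordered so that all partial sums have norm at most $d\beta$. We apply it to the vectors $(\lambda_l(\CC_i)-\lambda_l(M)/N)_l$, with the supremum norm, and obtain (4).
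\end{proof}

\section{Canonical maps}\label{S3}
Write $ju=\operatorname{Im}(\bar u\,du)$, and let $\mathscr H$ be the space of harmonic $1$-forms. For $T\in\ZZ$ let $j_T=2\pi d^*\Delta^{-1}T^\flat$, so that $dj_T=2\pi T^\flat$. The following is a version of the canonical harmonic map of \cite{BBH}; see also \cite{ABO2}.

\begin{definition}
A map $u\in W^{1,1}(M,S^1)$ is \emph{canonical} for $T$ if $h(u):=ju-j_T$ belongs to $\mathscr H$. The set of these maps is denoted by $\U_T$.
\end{definition}

This set is not empty. Indeed, if $T=\partial S$, put $\alpha_S=-2\pi\Delta^{-1}d^*S^\flat$. The Hodge decomposition gives
$$
d\alpha_S=-2\pi S^\flat+j_T+2\pi h_S,
$$
where $h_S$ is the harmonic part of $S^\flat$. Thus $\alpha_S$ is a $BV$ function with no Cantor part and with jumps in $2\pi\Z$. By the chain rule,
\begin{equation}\label{alpha}
e^{i\alpha_S}\in\U_T,\qquad h(e^{i\alpha_S})=2\pi h_S,\qquad \|\alpha_S\|_{L^1}+|h_S|\leq C\M(S).
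\end{equation}

The set $\G=\U_0$ is the group of harmonic maps $M\to S^1$. The homomorphism $j:\G\to\mathscr H$ has kernel $S^1$, and its image is a full lattice. Each $\U_T$ is an orbit of $\G$. We regard a canonical map as the point $(u,h(u))$ of the Hilbert space
$$
\EE=L^2(M,\C)\times\mathscr H.
$$
The group $\G$ acts on $\EE$ by the isometries $\gamma\cdot(w,h)=(\gamma w,h+j\gamma)$.

\begin{lemma}\label{Lcan}
Fix $\Lambda>0$.
\begin{enumerate}
\item If $T_k\to T$ in $\ZZ_\Lambda$, $u_k\in\U_{T_k}$, and $h(u_k)$ is bounded, then a subsequence of $u_k$ converges in $\EE$ to an element of $\U_T$.
\item On $\ZZ_\Lambda$, the distance $\dist_\EE(\U_T,\U_{T'})$ is uniformly equivalent to $\F(T-T')$.
\item There is $d_0>0$, depending only on $M$, such that every $z\in\EE$ with $\dist(z,\U_T)\leq d_0$ has a unique nearest point $\nn(z,T)\in\U_T$. This point is continuous in $(z,T)$ for $T\in\ZZ_\Lambda$, and is equivariant in $z$.
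\end{enumerate}
\end{lemma}

\begin{proof}
The operator $d^*\Delta^{-1}$ is compact from measures to $L^1$, so $j_{T_k}\to j_T$ in $L^1$. Since $du_k=iu_k\,ju_k$, assertion (1) follows from Rellich's theorem.

The action of $\G$ allows us to assume that harmonic parts are bounded. Then (1) shows that the distance in (2) is continuous on the compact set $\ZZ_\Lambda\times\ZZ_\Lambda$. It vanishes only on the diagonal, which proves (2).

The set $\U_T$ is a union of circles $S^1u$, whose harmonic parts differ by lattice vectors. For $d_0$ small, only one circle is close to $z=(w,h)$, and $\int w\bar u\neq0$ on it. The nearest point is the one for which this integral is positive. Continuity follows from (1) and uniqueness.
\end{proof}

In particular, $T\mapsto\nn(z,T)$ is a local section, and the sets $\U_T$ form a principal $\G$-bundle over $\ZZ_\Lambda$. Every sweepout defined on a segment or on a disc therefore has a continuous lift.

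\begin{lemma}\label{Lalm}
Let $\Phi$ be a sweepout of a segment or a disc that vanishes on the boundary, and let $u$ be a lift. The following hold up to signs that depend only on conventions.
\begin{enumerate}
\item For the segment $[0,1]$, the class $[u(1)]-[u(0)]$ is Poincar\'e dual to Almgren's class of $\Phi$.
\item For the disc, $u|_{\partial\mathbb D}$ is a loop in a circle $S^1\gamma$, with $\gamma\in\G$. If its winding number is $d$, then Almgren's class of $\Phi$ is $d[M]$.
\end{enumerate}
\end{lemma}

\begin{proof}
We recall Almgren's definition. Take a fine triangulation. For each oriented edge $e=(v,v')$, fill $\Phi(v')-\Phi(v)$ with a current $S_e$ of small mass, equal to zero if $e$ lies in the boundary. For each triangle $\sigma$, fill $\sum_{e\subset\partial\sigma}S_e$ with an $n$-current $U_\sigma$ of small mass. The class of $\Phi$ is that of $\sum S_e$ for the segment, and that of $\sum U_\sigma$ for the disc.

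By \eqref{alpha}, the map $u(v')\overline{u(v)}e^{-i\alpha_{S_e}}$ belongs to $\G$ and is close to $1$ in $\EE$. It is thus a constant $e^{ic_e}$ with $c_e$ small. In particular $h(u(v'))-h(u(v))=2\pi h_{S_e}$. Summing over the edges gives (1), since $H^1(M,\Z)$ has no torsion.

For a triangle, $\sum_{e\subset\partial\sigma}\alpha_{S_e}=\mp2\pi(U_\sigma-\overline U_\sigma)$, where $\overline U_\sigma$ is the mean of the integer-valued function $U_\sigma$. Hence $\sum_{e\subset\partial\sigma}c_e\pm2\pi\overline U_\sigma$ lies in $2\pi\Z$. It is small, so it vanishes. When we sum over $\sigma$, the interior edges cancel and the boundary edges contribute $2\pi d$. This gives (2).
\end{proof}

\begin{definition}
A \emph{datum} $\D=(X,Y,P,g)$ consists of a finite simplicial complex $X$, a possibly empty subcomplex $Y$, a principal circle bundle $P\to X$, and a continuous equivariant map $g:P|_Y\to\G$.

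We let $c_\ve(\D)$ be the infimum of $\max_PE_\ve\circ F$ over the continuous equivariant maps $F:P\to H$ that extend $g$.

A sweepout $\Phi:X\to\ZZ$ is \emph{admissible} if $g$ has a continuous equivariant extension $u:P\to\EE$ with $u(q)\in\U_{\Phi(x)}$ whenever $q$ lies over $x$. We let $W(\D)\in[0,\infty]$ be the infimum of $\sup_x\M(\Phi(x))$ over the admissible sweepouts.
\end{definition}

\section{Vortex construction with parameters}\label{S4}

\begin{proposition}\label{Pint}
Let $m\geq1$, $\Lambda>0$, $\de\in(0,1)$, and let $\kappa$ be a nondecreasing function with $\kappa(0^+)=0$. There is $\eta>0$ with the following property. Let $X$ be a finite simplicial complex of dimension at most $m$, and let $Y$ be a subcomplex. Assume that each simplex $\sigma$ carries a cycle $T_\sigma\in\ZZ_\Lambda$ such that
\begin{itemize}
\item $|T_\sigma|(\CC)\leq\kappa(\rho)$ for every closed coordinate cube $\CC$ of side $\rho$,
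\item $\F(T_\sigma-T_\tau)\leq\eta$ if $\tau\subset\sigma$,
\item $T_\sigma=0$ if $\sigma\subset Y$.
\end{itemize}
Then there is a sweepout $\Phi:X\to\ZZ_{\Lambda+\de}$, vanishing on $Y$, such that $\F(\Phi(x)-T_\sigma)\leq\de$ for $x\in\sigma$, and
\begin{equation}\label{unif}
\limsup_{t\to0}\ \sup_{x\in X}N_t(\Phi(x))^2\leq\Lambda+\de .
\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1. Choice of the parameters.}
Let $\beta>0$ be a small number, to be fixed at the end in terms of $m,\Lambda,\de$, and $M$. We choose side lengths $\beta\geq\rho_1\geq\dots\geq\rho_m>0$ successively, so that
\begin{equation}\label{rho}
d_k(m+1)\kappa(\rho_k)\leq\beta,\qquad d_k:=1+(k+1)!\prod_{j<k}(C_{\rho_j}+1).
\end{equation}
Below, $C_*$ denotes constants that depend only on $M$, $m$, and these lengths. The number $\eta$ is chosen last, so that $C_*\eta\leq\beta/10$ for the finitely many constants $C_*$ that occur.

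\medskip\noindent
{\bf Step 2. Polyhedral approximation and connections.}
Write $T_\sigma=\partial S$ and apply the approximation theorem \cite[4.2.20]{Fed} to $S$. Taking boundaries, we obtain integral polyhedral cycles $V$ in arbitrarily thin neighborhoods of $M$. They converge to $T_\sigma$ in the flat norm, and their Euclidean masses converge too. By Reshetnyak's continuity theorem, the measures $|\Pi_\#V|$ are dominated by measures that converge weakly to $|T_\sigma|$.

We may thus replace each $T_\sigma$ with a chain $\Pi_\#V_\sigma$ at flat distance at most $\eta$. Its mass is at most $\Lambda+\eta$, and its mass in each cube of side $\rho_k$ is at most $\kappa(\rho_k)+\eta$. We take $V_\sigma=0$ on $Y$, and keep the notation $T_\sigma$.

A \emph{flag} is a strictly increasing sequence of simplices, that is, a simplex of the barycentric subdivision. We associate to each flag $c$ with $q$ entries a chain $A(c)$ of dimension $n-3+q$, so that
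\begin{equation}\label{chainmap}
A(\sigma)=T_\sigma,\qquad \partial A(c)=A(\partial c)\quad\text{and}\quad\M(A(c))\leq C\eta\quad\text{for }q\geq2 .
\end{equation}
For $q=2$, the cycle $V_\sigma-V_\tau$ bounds a current of mass at most $C\eta$ close to $M$. The deformation theorem \cite[4.2.9]{Fed} provides a polyhedral filling with the same kind of bound, which we project onto $M$. For $q=3$, the isoperimetric inequality fills $A(\partial c)$ with an $n$-current of mass at most $C\eta$. It is locally constant outside a semialgebraic set, so it is a chain. For $q=4$, $A(\partial c)$ is an $n$-cycle of small mass, hence zero. We put $A(c)=0$ for $q\geq4$, and also for all flags in $Y$.

\medskip\noindent
{\bf Step 3. Replacement cube by cube.}
By induction on $k\geq1$, we give each $k$-simplex $\sigma$ an ordered grid of side $\rho_k$, with cubes $\CC^\sigma_i$ and regions $R^\sigma_i$, $i\leq N_\sigma$. Simultaneously, we define chains $A_a(c)$. They depend on
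\begin{itemize}
\item a \emph{full} flag $(\sigma_0,\dots,\sigma_k)$, meaning that $\dim\sigma_j=j$, which we omit from the notation,
\item a multi-index $a=(a_1,\dots,a_k)$ with $0\leq a_j\leq N_{\sigma_j}$,
\item a possibly empty flag $c$ of simplices that strictly contain $\sigma_k$.
\end{itemize}
The boundary of a flag with one entry is the empty flag, and the boundary of the empty flag is zero. We write $T_a=A_a(\emptyset)$ and call it a \emph{state}.

For $k=0$, set $A_a(c)=A(\sigma_0,c)$. For $a=(a',a_k)$ and $R=R^{\sigma_k}_{a_k}$, set
\begin{equation}\label{rec}
A_a(c)=A_{a'}(c)+\partial\big(A_{a'}(\sigma_k,c)\res R\big)-A_{a'}(\sigma_k,\partial c)\res R .
\end{equation}
The grid of $\sigma=\sigma_k$ is given by Lemma \ref{Lgrid}. The list consists of all the chains defined so far. The $B_l$ are the chains $A_{a'}(\sigma)$, and the $\lambda_l$ are the measures $|T_{a'}|$ and $|T_\sigma|$, for all full flags ending at $\sigma$ and all $a'$. There are at most $d_k$ of each.

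Since $\partial\partial=0$, formula \eqref{rec} preserves the identities
\begin{equation}\label{inv}
\partial T_a=0,\qquad \partial A_a(c)=A(c)-A_a(\partial c)\quad\text{for }c\neq\emptyset,
\end{equation}
which hold for $k=0$ by \eqref{chainmap}. In particular,
$$
\partial A_{a'}(\sigma_k,c)=A(\sigma_k,c)-A_{a'}(c)+A_{a'}(\sigma_k,\partial c).
$$
Inserting this in \eqref{rec}, we find
\begin{equation}\label{paste}
A_a(c)=A_{a'}(c)\res(M\setminus R)+A(\sigma_k,c)\res R+\langle A_{a'}(\sigma_k,c),R\rangle .
\end{equation}
For $c=\emptyset$, this says that $T_{a'}$ is replaced with $T_{\sigma_k}$ in $R$, and that the traces are connected along $\partial R$. The formulas also show the following.
\begin{enumerate}
\item[(a)] If $a_j=0$, the $j$-th step has no effect. If $a_j=N_{\sigma_j}$, the result does not depend on $\sigma_i$ and $a_i$ for $i<j$. If $\sigma_k\subset Y$, then $T_a=0$.
\item[(b)] The difference $D_jT_a:=T_{a+e_j}-T_a$ is supported in the cube $\CC^{\sigma_j}_{a_j+1}$, because all the operations in \eqref{rec} are linear and local.
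\end{enumerate}

We claim that $\M(A_a(c))\leq C_*\eta$ for $c\neq\emptyset$, and argue by induction using \eqref{paste}. If $c$ has at least two entries, the last term vanishes for dimensional reasons. If $c$ has one entry, then $A_{a'}(\sigma_k,c)$ is an $n$-chain. Its mass and, by \eqref{inv}, the mass of its boundary are at most $C_*\eta$. So Lemma \ref{Lgrid}(3) applies, and the claim follows.

For $c=\emptyset$, Lemma \ref{Lgrid}(2) now bounds the last term of \eqref{paste} by $C_*\eta$. Therefore
\begin{equation}\label{dom}
|T_a|\leq\sum_{j=0}^k|T_{\sigma_j}|+\text{a measure of mass at most }C_*\eta .
\end{equation}
By \eqref{dom} for $a'$, \eqref{rho}, and Lemma \ref{Lgrid}(4),
$$
\M(T_a)\leq\Big(1-\frac{a_k}{N_{\sigma_k}}\Big)\M(T_{a'})+\frac{a_k}{N_{\sigma_k}}\M(T_{\sigma_k})+2\beta+C_*\eta .
$$
We iterate this inequality, and also use (b), \eqref{dom}, \eqref{rec}, and \eqref{inv}. This gives
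\begin{equation}\label{states}
\M(T_a)\leq\Lambda+(2m+1)\beta,\qquad \M(D_jT_a)\leq3\beta,\qquad \F(T_a-T_{\sigma_k})\leq\beta .
\end{equation}

\medskip\noindent
{\bf Step 4. Separation of the sheets.}
There are finitely many states. Take a stratification compatible with all of them and with all the cubes. Each state is then of the form $T=\sum_\Sigma\theta_\Sigma(T)[\Sigma]$, where $\Sigma$ ranges over oriented smooth cells of dimension $n-2$.

On each $\Sigma$, choose a unit normal field $\nu$ and a smooth compactly supported function $\varphi\geq0$ that vanishes only on a set of very small area. The support of $\varphi$ is at positive distance from the other $(n-2)$-cells. For $l\in\Z$ and small $\zeta>0$, let $\Sigma^l$ be the image of $\Sigma$ under $y\mapsto\exp_y(l\zeta\varphi(y)\nu(y))$. Then $[\Sigma^l]-[\Sigma]$ bounds a current of mass $O(\zeta)$. The finitely many sheets $\Sigma^l$ that we need meet only where $\varphi=0$. Define $\tilde T$ by replacing $\theta[\Sigma]$ with
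$$
\sum_{0<l\leq\theta}[\Sigma^l]\quad\text{if }\theta\geq0,\qquad\qquad-\sum_{\theta<l\leq0}[\Sigma^l]\quad\text{if }\theta<0 .
$$

Let $T$ and $T'$ be states or zero. Over $\Sigma$, the difference $\tilde T-\tilde T'$ consists of $|\theta_\Sigma(T)-\theta_\Sigma(T')|$ distinct sheets. Choosing first the functions $\varphi$ and then $\zeta$, we obtain $\M_2(\tilde T-\tilde T')\leq\M(T-T')+\beta$ and $\F(\tilde T-T)\leq\beta$. By \eqref{states},
\begin{equation}\label{split}
\M_2(\tilde T_a)\leq\Lambda+(2m+2)\beta,\qquad\M_2(D_j\tilde T_a)\leq4\beta,\qquad\F(\tilde T_a-T_{\sigma_k})\leq2\beta .
\end{equation}
These cycles all have finite growth. Property (a) persists, since $\tilde T$ depends only on $T$.

For a nonempty $I\subset\{1,\dots,k\}$, let $D_I=\prod_{j\in I}D_j$. The cycle $D_I\tilde T_a$ is a signed sum of $2^{|I|-1}$ first differences, so
\begin{equation}\label{mixed}
\M_2(D_I\tilde T_a)\leq4^m\beta .
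\end{equation}
By (b), a cell $\Sigma$ contributes to $D_I\tilde T_a$ only if it is contained in $\CC^{\sigma_j}_{a_j+1}$ for every $j\in I$. Thus, if $D_I\tilde T_a\neq0$ and $\zeta$ is small, its support and these cubes lie in one Euclidean ball of radius $C\rho_1$ centered on $M$.

\medskip\noindent
{\bf Step 5. The continuous family.}
Let $\hat\sigma$ be the barycenter of $\sigma$. Given a full flag, parametrize the corresponding barycentric simplex by $(t_1,\dots,t_k)\in[0,1]^k$, through
$$
x_0=\hat\sigma_0,\qquad x_j=(1-t_j)x_{j-1}+t_j\hat\sigma_j,\qquad x=x_k .
$$
Write $N_{\sigma_j}t_j=a_j+s_j$, with $a_j\in\{0,\dots,N_{\sigma_j}-1\}$ and $s_j\in[0,1]$. Fix once and for all a point of $M$ in each cube. Let $f_j$ be the homothety of $\R^\ell$ with ratio $s_j$, centered at the point of $\CC^{\sigma_j}_{a_j+1}$. Let $f_I$ be the composition of the $f_j$, $j\in I$, in increasing order, followed by $\Pi$. We define
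\begin{equation}\label{Phi}
\Phi(x)=\tilde T_a+\sum_{I\neq\emptyset}(f_I)_\#D_I\tilde T_a ,
\end{equation}
omitting the terms with $D_I\tilde T_a=0$. The homotheties preserve the ball found in Step 4, so each term is defined. Each term of the sum is a cycle in a small ball, and thus belongs to $\ZZ$.

If $s_j=0$, the terms with $j\in I$ vanish. If $s_j=1$, the terms indexed by $I$ and $I\cup\{j\}$ combine and give the formula for $a+e_j$ and $s_j=0$. Together with the homotopy formula, this shows that \eqref{Phi} is continuous in $(t_1,\dots,t_k)$.

Let $j$ be the last index with $t_j=1$, where $t_0=1$. By (a), the value of \eqref{Phi} depends only on $\sigma_j$ and on the pairs $(\sigma_i,t_i)$ with $i>j$ and $t_i>0$. These are determined by the point $x$. Hence $\Phi$ is well defined and continuous on $X$, and it vanishes on $Y$.

On the small ball, chords of $M$ are almost tangent to $M$, and $d\Pi$ is close to the tangential projection. Therefore $f_I$ is either constant or satisfies the hypothesis of Lemma \ref{LN}(2), with $s=\prod_{j\in I}s_j$ and $L$ depending only on $M$. It follows that the cycles $\Phi(x)$ have uniformly bounded growth, so $\Phi$ is a sweepout. By Lemma \ref{LN}, \eqref{split}, and \eqref{mixed},
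$$
\M(\Phi(x))\leq\Lambda+C_m\beta,\qquad\F(\Phi(x)-T_{\sigma_k})\leq C_m\beta,
$$
and
$$
\limsup_{t\to0}\sup_xN_t(\Phi(x))\leq(\Lambda+C_m\beta)^{1/2}+C_m\beta^{1/2},
$$
where $C_m$ depends only on $m$ and $M$. Every $x\in\sigma$ belongs to the simplex of a full flag ending at $\sigma$. Choosing $\beta$ small completes the proof.
\end{proof}

\section{Upper bound for the min-max energy}\label{S5}
The energy of a regularized canonical map is controlled by the quantities $N_s$.

\begin{lemma}\label{Lrec}
Let $T\in\ZZ$ and $u\in\U_T$. For $0<t\leq1$,
\begin{equation}\label{dir}
\|de^{-t\Delta}u\|_{L^2}^2\leq e^{Ct}\Big(8\pi^2\int_t^\infty\|e^{-s\Delta}T^\flat\|_{L^2}^2\,ds+\|h(u)\|^2_{L^2}+C\M(T)\Big)
\end{equation}
and
\begin{equation}\label{pot}
\int_M(1-|e^{-t\Delta}u|^2)^2\leq2\int_0^t\|de^{-s\Delta}u\|_{L^2}^2\,ds .
\end{equation}
\end{lemma}

\begin{proof}
Let $v=e^{-t\Delta}u$. By \eqref{heat}, we have $|dv|\leq L:=Ct^{-1/2}$ and $|dv|\leq e^{Ct}e^{-t\Delta}|ju|$. Let $f(r)=r^2$ for $r\leq L$, and $f(r)=2Lr-L^2$ for $r\geq L$. This function is convex, increasing, and $2L$-Lipschitz. It satisfies $f(r)\leq r^2$, and $f(\lambda r)\leq\lambda^2f(r)$ for $\lambda\geq1$. Jensen's inequality gives
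$$
e^{-2Ct}\int|dv|^2\leq\int f(|ju|)\leq\|e^{-t\Delta}ju\|_{L^2}^2+2L\|ju-e^{-t\Delta}ju\|_{L^1}.
$$
Since $\Delta ju=2\pi d^*T^\flat$, the last norm is at most
$$
2\pi\int_0^t\|d^*e^{-s\Delta}T^\flat\|_{L^1}\,ds\leq C\sqrt t\,\M(T).
$$
As $T^\flat$ is exact,
$$
\|e^{-t\Delta}j_T\|_{L^2}^2=4\pi^2\langle T^\flat,\Delta^{-1}e^{-2t\Delta}T^\flat\rangle=8\pi^2\int_t^\infty\|e^{-s\Delta}T^\flat\|_{L^2}^2\,ds .
$$
This proves \eqref{dir}. Since $|v|\leq1$, the left-hand side of \eqref{pot} is at most $\|u\|_{L^2}^2-\|v\|_{L^2}^2$, which equals the right-hand side.
\end{proof}

\begin{proposition}\label{Pup}
For every datum $\D$, we have $\limsup_{\ve\to0}c_\ve(\D)/(\pi|\log\ve|)\leq W(\D)$.
\end{proposition}

\begin{proof}
Let $\Phi_0$ be an admissible sweepout with masses at most $\Lambda$, let $u_0$ be its lift, and let $\de>0$ be small. Subdivide $X$ finely and apply Proposition \ref{Pint} to the cycles $T_\sigma=\Phi_0(\hat\sigma)$. The resulting sweepout $\Phi$ is within $2\de$ of $\Phi_0$. By Lemma \ref{Lcan}, the formula $u(q)=\nn(u_0(q),\Phi(x))$, for $q$ over $x$, defines a continuous equivariant lift of $\Phi$ that extends $g$. Its harmonic part is bounded, because $P$ is compact.

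By \eqref{heat} and \eqref{unif}, there is $s_0>0$ such that
$$
\|e^{-s\Delta}\Phi(x)^\flat\|_{L^2}^2\leq\frac{\Lambda+2\de}{8\pi s}\qquad\text{for all }x\in X\text{ and }s\leq s_0 .
$$
For $s\geq s_0$ this norm decays exponentially, uniformly in $x$, because $\Phi(x)^\flat$ is exact. Hence \eqref{dir} gives, uniformly in $q$ as $t\to0$,
$$
\|de^{-t\Delta}u(q)\|_{L^2}^2\leq\pi(\Lambda+2\de)\log\frac1t+O(1).
$$
Take $t=\ve^2/|\log\ve|^2$. By \eqref{pot}, the potential energy is $O(\ve^{-2}t|\log t|)=o(1)$. Therefore
$$
\max_{q\in P}E_\ve(e^{-t\Delta}u(q))\leq\pi(\Lambda+2\de+o(1))|\log\ve| .
$$

It remains to restore the boundary values. The map $g$ takes values in finitely many circles $S^1\gamma$, hence in a finite-dimensional complex space of smooth functions. Extend it to a continuous equivariant map $\hat g$ from $P$ to this space, and set
$$
F=e^{-t\Delta}u+(\hat g-e^{-t\Delta}\hat g).
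$$
This map is continuous into $H$, is equivariant, and extends $g$. The correction is $O(t)$ in $C^1(M)$, so it changes the energy by $o(1)$. We let $\ve\to0$, then $\de\to0$, and take the infimum over $\Phi_0$.
\end{proof}

\section{Lower bound for the min-max energy}\label{S6}
Let $v_0\in H$ with $|v_0|\leq1$, and let $v_s$ solve $\partial_sv+\Delta v=\ve^{-2}(1-|v|^2)v$. This flow is global, is smooth for $s>0$, and depends continuously on $(s,v_0)$ in $H$. It commutes with the action of $S^1$, preserves the bound $|v|\leq1$, and does not increase the energy. The next lemma is a form of the parabolic monotonicity formula, and we follow Hamilton's proof \cite{Ham2}.

\begin{lemma}\label{Lflow}
For every ball, $\int_{B_r(y)}e_\ve(v_1)\leq Cr^{n-2}E_\ve(v_0)$.
\end{lemma}

\begin{proof}
We may assume that $r\leq1$. Let $\tau=1+r^2-s$ and $G=p_\tau(y,\cdot)$. Integration by parts gives
$$
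\frac d{ds}\int e_\ve(v)G=-\int\Big|\partial_sv+\frac{\nabla G\cdot\nabla v}G\Big|^2G-\int\Big(\nabla^2G-\frac{dG\otimes dG}G\Big)(\nabla v,\nabla v).
$$
Hamilton's matrix Harnack inequality \cite{Ham} states that, for $\tau\leq2$,
$$
\nabla^2G-\frac{dG\otimes dG}G\geq-\Big(\frac G{2\tau}+C+CG\log\frac4\tau\Big)\mathrm{Id}.
$$
So $\Psi=\tau\int e_\ve(v)G$ satisfies $\Psi'\leq C\log(4/\tau)\Psi+CE_\ve(v_0)$. The logarithm is integrable, and Gr\"onwall's lemma gives $\Psi(1)\leq CE_\ve(v_0)$. Finally, $G\geq r^{-n}/C$ on $B_r(y)$ when $s=1$.
\end{proof}

We next remove the smooth part of the phase. Fix a smooth map $\Theta(w)=\chi(|w|)w$, with $\chi\geq0$, $|\Theta|\leq1$, and $\Theta(w)=w/|w|$ for $|w|\geq1/2$. Given $v\in H$ with $|v|\leq1$, write the Hodge decomposition $j\Theta(v)=d\phi+d^*\psi+h$, with $\int\phi=0$, and define
$$
z(v)=(e^{-i\phi}\Theta(v),h)\in\EE .
$$
The map $z$ is continuous and $S^1$-equivariant, and $z(\gamma)=\gamma$ for $\gamma\in\G$.

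\begin{lemma}\label{Lcomp}
Let $\Lambda,K,B,\beta>0$. For $\ve$ small enough, the following hold for every $v\in H$ with $|v|\leq1$.
\begin{enumerate}
\item Assume that $E_\ve(v)\leq\pi\Lambda|\log\ve|$ and $\int_{B_r(y)}e_\ve(v)\leq\pi Kr^{n-2}|\log\ve|$ for all balls. Then $\dist(z(v),\U_T)\leq\beta$ for some $T\in\ZZ_\Lambda$ with growth $K$.
\item If $E_\ve(v)\leq B$, then $\dist(z(v),\G)\leq\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a sequence $v=v_\ve$, $\ve\to0$, with energy $O(|\log\ve|)$. We use the compactness and lower bound theorem of \cite{JS,ABO}, which carries over to $M$ through almost isometric charts. It states that, along a subsequence, $d(jv)\to2\pi T^\flat$ in $(C^{0,\alpha})^*$ for all $\alpha\in(0,1]$. Here $T$ is an integral cycle, and
$$
\pi|T|(O)\leq\liminf_{\ve\to0}\frac1{|\log\ve|}\int_Oe_\ve(v)\qquad\text{for every open set }O .
$$
Thus $T$ has the required mass and growth in case (1), and $T=0$ in case (2). Arguing by contradiction, it suffices to show that $T\in\ZZ$ and that $\dist(z(v),\U_T)\to0$ along a further subsequence.

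Fix $1<p<n/(n-1)$. By Morrey's embedding, $d(jv)$ converges in $W^{-1,p}$. Moreover, $|j\Theta(v)-jv|\leq C(1-|v|^2)|\nabla v|$, which tends to zero in $L^p$ by H\"older's inequality. Hence $d^*\psi\to j_T$ in $L^p$.

Choose $\gamma\in\G$ such that $h-j\gamma$ is bounded. We may assume that this form converges to some $h_0$. Let $w=\bar\gamma e^{-i\phi}\Theta(v)$. The forms $d\phi$, $j\gamma$, and $dw$ are $O(|\log\ve|^{1/2})$ in $L^2$, while $|w|=1$ outside a set of volume $O(\ve^2|\log\ve|)$. Therefore, in $L^1$,
$$
jw=d^*\psi+(h-j\gamma)+(1-|w|^2)(d\phi+j\gamma)\to j_T+h_0,\qquad dw-iw\,jw\to0 .
$$
So a subsequence of $w$ converges in $L^2$ to a map $u\in W^{1,1}(M,S^1)$ with $ju=j_T+h_0$. Up to sign, $T$ is the boundary of almost every level set of $u$ \cite{ABO2}. Thus $T\in\ZZ$ and $u\in\U_T$. We have shown that $\bar\gamma\cdot z(v)\to u$, and $\G$ acts by isometries.
\end{proof}

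\begin{proposition}\label{Plow}
Given $m,\Lambda,B,\de>0$, there is $\ve_0>0$ with the following property. Let $\ve<\ve_0$, and let $\D$ be a datum with $\dim X\leq m$ and $E_\ve\circ g\leq B$. If $c_\ve(\D)<\pi\Lambda|\log\ve|$, then $W(\D)\leq\Lambda+\de$.
\end{proposition}

\begin{proof}
Take a family $F_0$ for $\D$ with energy below $\pi\Lambda|\log\ve|$. Composing with the retraction onto the unit disc, we may assume that $|F_0|\leq1$. Let $F_s$ be its evolution by the flow. By Lemma \ref{Lflow}, the maps $F_1(q)$ satisfy the hypotheses of Lemma \ref{Lcomp}(1) with $K=C\Lambda$.

We may reduce $\de$. By Lemma \ref{Lcan}(2), we can thus assume that $\dist(\U_T,\U_{T'})\leq d_0/2$ whenever $T,T'\in\ZZ_{\Lambda+1}$ and $\F(T-T')\leq\de$. Let $\eta$ be given by Proposition \ref{Pint} for $\kappa(\rho)=CK\rho^{n-2}$. Choose $\beta\leq d_0/4$ such that, on $\ZZ_\Lambda$, the inequality $\dist(\U_T,\U_{T'})\leq3\beta$ implies $\F(T-T')\leq\eta$. Let $\ve_0$ be given by Lemma \ref{Lcomp}. None of these choices depends on $\D$.

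Subdivide $X$ so that the continuous map $X\to\EE/S^1$ induced by $z\circ F_1$ has oscillation at most $\beta$ on each simplex. For each $\sigma$, Lemma \ref{Lcomp} gives a cycle $T_\sigma\in\ZZ_\Lambda$ with growth $K$ such that $\dist(z(F_1(q)),\U_{T_\sigma})\leq\beta$ for $q$ over $\hat\sigma$. By part (2) of that lemma, we can take $T_\sigma=0$ for $\sigma\subset Y$.

Proposition \ref{Pint} applies and yields a sweepout $\Phi$ with masses at most $\Lambda+\de$. For $q$ over $x$, we have $\dist(z(F_1(q)),\U_{\Phi(x)})\leq2\beta+d_0/2\leq d_0$. Hence
$$
u(q)=\nn(z(F_1(q)),\Phi(x))
$$
is a continuous equivariant lift of $\Phi$.

Over $Y$, Lemma \ref{Lcomp}(2) applies to every $F_s(q)$. So $s\mapsto\nn(z(F_s(q)),0)$ is an equivariant homotopy in $\G$ from $g$ to $u$. It stays in the circle $S^1g(q)$. Therefore $u(q)=e^{i\vartheta(x)}g(q)$ for a continuous function $\vartheta:Y\to\R$. Extend $\vartheta$ to $X$. The lift $e^{-i\vartheta}u$ shows that $\Phi$ is admissible.
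\end{proof}

\section{Proof of the main results}\label{S7}
For a fixed datum, $E_\ve\circ g$ is bounded independently of $\ve$. Propositions \ref{Pup} and \ref{Plow} therefore give
\begin{equation}\label{main}
\lim_{\ve\to0}\frac{c_\ve(\D)}{\pi|\log\ve|}=W(\D).
\end{equation}
When $P=X\times S^1$, equivariant maps on $P$ are the same as maps on $X$. Note also that $W(\alpha)=W(-\alpha)$, as one sees by replacing $\Phi$ with $-\Phi$.

\begin{proof}[Proof of Theorem \ref{T1}]
Take $X=\overline{\mathbb D}$, $Y=\partial\mathbb D$, the trivial bundle, and $g(y)\equiv y$. Then $c_\ve(\D)=c_\ve$. A sweepout that vanishes on $Y$ has a lift. After multiplication by a fixed element of $\G$, its boundary values form a loop of constant maps. If this loop has winding number one, multiplication by a suitable $e^{i\vartheta(x)}$ turns it into $g$. By Lemma \ref{Lalm}(2), the admissible sweepouts are thus exactly those that represent $[M]$, up to a fixed sign. The theorem follows from \eqref{main}.
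\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Take $X=[0,1]$, $Y=\{0,1\}$, $g(0)=\gamma_0$, and $g(1)=\gamma_1$. A sweepout that vanishes on $Y$ has a lift starting at $\gamma_0$. It is admissible if and only if this lift ends in $S^1\gamma_1$. By Lemma \ref{Lalm}(1), this means that it represents $\alpha$, up to a fixed sign. We conclude by \eqref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Here $\G=S^1$. A sweepout is admissible for $(X,\emptyset,P)$ if and only if its bundle of canonical maps is isomorphic to $P$. Hence
$$
\omega_p=\inf_\D W(\D),\qquad c_{\ve,p}=\inf_\D c_\ve(\D),
$$
where both infima run over the data with $Y=\emptyset$ and $e(P)^p\neq0$. Proposition \ref{Pup} gives $\limsup c_{\ve,p}/(\pi|\log\ve|)\leq\omega_p$.

Restriction to the $2p$-skeleton is injective on $H^{2p}(X,\Z)$, so we may assume that $\dim X\leq2p$ in both infima. Proposition \ref{Plow} is uniform over these data. It gives $\liminf c_{\ve,p}/(\pi|\log\ve|)\geq\omega_p$.
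\end{proof}

\begin{thebibliography}{CFW}

\bibitem[ABO1]{ABO2} G. Alberti, S. Baldo, and G. Orlandi, \emph{Functions with prescribed singularities}, J. Eur. Math. Soc. 5 (2003).

\bibitem[ABO2]{ABO} G. Alberti, S. Baldo, and G. Orlandi, \emph{Variational convergence for functionals of Ginzburg--Landau type}, Indiana Univ. Math. J. 54 (2005).

\bibitem[Alm]{Alm} F. J. Almgren, \emph{The homotopy groups of the integral cycle groups}, Topology 1 (1962).

\bibitem[BBH]{BBH} F. Bethuel, H. Brezis, and F. H\'elein, \emph{Ginzburg--Landau vortices}, Birkh\"auser, 1994.

\bibitem[BCR]{BCR} J. Bochnak, M. Coste, and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem[CFW]{CFW} G. Canevari, H. Fu, and W. Wang, \emph{Asymptotics of minimizers for Ginzburg--Landau-type functionals in high dimensions}, arXiv:2605.04442.

\bibitem[Che]{Che} D. R. Cheng, \emph{Geometric variational problems: regular and singular behavior}, Ph.D. thesis, Stanford University, 2017.

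\bibitem[DP]{DP} G. De Philippis and A. Pigati, \emph{Non-degenerate minimal submanifolds as energy concentration sets: a variational approach}, Comm. Pure Appl. Math. 77 (2024).

\bibitem[Dey]{Dey} A. Dey, \emph{A comparison of the Almgren--Pitts and the Allen--Cahn min-max theory}, Geom. Funct. Anal. 32 (2022).

\bibitem[Fed]{Fed} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem[GG]{GG} P. Gaspar and M. A. M. Guaraco, \emph{The Allen--Cahn equation on closed manifolds}, Calc. Var. Partial Differential Equations 57 (2018).

\bibitem[GS]{GS} V. S. Grinberg and S. V. Sevast'yanov, \emph{Value of the Steinitz constant}, Funct. Anal. Appl. 14 (1980).

\bibitem[Gua]{Gua} M. A. M. Guaraco, \emph{Min-max for phase transitions and the existence of embedded minimal hypersurfaces}, J. Differential Geom. 108 (2018).

\bibitem[Gut]{Gut} L. Guth, \emph{Minimax problems related to cup powers and Steenrod squares}, Geom. Funct. Anal. 18 (2009).

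\bibitem[GL]{GL} L. Guth and Y. Liokumovich, \emph{Parametric inequalities and Weyl law for the volume spectrum}, Geom. Topol. 29 (2025).

\bibitem[Ham1]{Ham} R. S. Hamilton, \emph{A matrix Harnack estimate for the heat equation}, Comm. Anal. Geom. 1 (1993).

\bibitem[Ham2]{Ham2} R. S. Hamilton, \emph{Monotonicity formulas for parabolic flows on manifolds}, Comm. Anal. Geom. 1 (1993).

\bibitem[JSo]{JS} R. L. Jerrard and H. M. Soner, \emph{The Jacobian and the Ginzburg--Landau energy}, Calc. Var. Partial Differential Equations 14 (2002).

\bibitem[JSt]{JSt} R. L. Jerrard and P. Sternberg, \emph{Critical points via $\Gamma$-convergence: general theory and applications}, J. Eur. Math. Soc. 11 (2009).

\bibitem[LR]{LR} F.-H. Lin and T. Rivi\`ere, \emph{Complex Ginzburg--Landau equations in high dimensions and codimension two area minimizing currents}, J. Eur. Math. Soc. 1 (1999).

\bibitem[MN]{MN} F. C. Marques and A. Neves, \emph{Min-max theory and the Willmore conjecture}, Ann. of Math. 179 (2014).

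\bibitem[MZ]{MZ} N. G. Meyers and W. P. Ziemer, \emph{Integral inequalities of Poincar\'e and Wirtinger type for BV functions}, Amer. J. Math. 99 (1977).

\bibitem[PPS]{PPS} D. Parise, A. Pigati, and D. Stern, \emph{Convergence of the self-dual $U(1)$-Yang--Mills--Higgs energies to the $(n-2)$-area functional}, Comm. Pure Appl. Math. 77 (2024).

\bibitem[PS]{PS} A. Pigati and D. Stern, \emph{Quantization and non-quantization of energy for higher-dimensional Ginzburg--Landau vortices}, Ars Inven. Anal. (2023).

\bibitem[Pit]{Pit} J. T. Pitts, \emph{Existence and regularity of minimal surfaces on Riemannian manifolds}, Princeton University Press, 1981.

\bibitem[Riv]{Riv} T. Rivi\`ere, \emph{Line vortices in the $U(1)$-Higgs model}, ESAIM Control Optim. Calc. Var. 1 (1996).

\bibitem[Rom]{Rom} C. Rom\'an, \emph{Three dimensional vortex approximation construction and $\ve$-level estimates for the Ginzburg--Landau functional}, Arch. Ration. Mech. Anal. 231 (2019).

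\bibitem[San]{San} E. Sandier, \emph{Ginzburg--Landau minimizers from $\R^{n+1}$ to $\R^n$ and minimal connections}, Indiana Univ. Math. J. 50 (2001).

\bibitem[Ste1]{Ste2} D. Stern, \emph{Mountain pass energies between homotopy classes of maps}, preprint, 2018.

\bibitem[Ste2]{Ste} D. Stern, \emph{Existence and limiting behavior of min-max solutions of the Ginzburg--Landau equations on compact manifolds}, J. Differential Geom. 118 (2021).

\bibitem[YC]{YC} Y. Yomdin and G. Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, 2004.

\end{thebibliography}

\end{document}
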